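\documentclass{amsart}
\usepackage{amssymb}
\usepackage[french,english]{babel}
\usepackage[T1]{fontenc}
\usepackage[colorlinks,linkcolor=blue,citecolor=cyan]{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem*{Thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rmk}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Hom}{\mathrm{Hom}}

\begin{document}

\title[Obstructions to deforming hyperbolic manifolds]{Higher obstructions to deforming arithmetic hyperbolic manifolds}
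\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Bergeron, Millson and Moeglin predicted that the conformal and projective deformation spaces of a closed congruence hyperbolic manifold of simple type and dimension $n\geq 4$ are cut out by quadratic equations. We disprove this for projective deformations of explicit $4$-manifolds. We also show that a cubic obstruction occurs on finite covers in every dimension $n\geq4$, but on no congruence cover when $n\geq 10$.

\medskip\noindent\textsc{R\'{e}sum\'{e}.}
\foreignlanguage{french}{Bergeron, Millson et Moeglin ont pr\'{e}dit que les espaces de d\'{e}formations conformes et projectives d'une vari\'{e}t\'{e} hyperbolique de congruence ferm\'{e}e, de type simple et de dimension $n\geq4$, sont d\'{e}finis par des \'{e}quations quadratiques. Nous donnons un contre-exemple projectif en dimension $4$. Nous montrons aussi qu'une obstruction cubique appara\^{i}t sur des rev\^{e}tements finis en toute dimension $n\geq4$, mais sur aucun rev\^{e}tement de congruence si $n\geq10$.}
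\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

A closed hyperbolic manifold $M=\Gamma\backslash\HH^n$ of dimension $n\geq3$ is rigid, but it may well deform as a conformally flat or as a real projective manifold. These deformations are governed by the germ of the scheme $\Hom(\Gamma,G)$ at the inclusion $\Gamma\subseteq\SO(n,1)\subseteq G$, where $G$ is $\SO(n+1,1)$ or $\SL_{n+1}(\R)$. The group $\SO(n,2)$ plays the same role in anti-de Sitter geometry. Up to conjugation the germ is given by the Kuranishi equations
\begin{equation}\label{Kur}
\kappa_2(u)+\kappa_3(u)+\kappa_4(u)+\dots=0,\qquad u\in H^1(\Gamma,\g),
\end{equation}
where $\kappa_j:H^1(\Gamma,\g)\rightarrow H^2(\Gamma,\g)$ is homogeneous of degree $j$ and $2\kappa_2(u)$ is the cup square $[u,u]$. Johnson and Millson \cite{JM87} constructed deformations by bending $M$ along embedded totally geodesic hypersurfaces, and found that for $n\geq4$ intersecting hypersurfaces can make $\kappa_2$ nonzero. One would like to know whether $\kappa_2$ is the only obstruction. For the fundamental group of a compact K\"{a}hler manifold and a reductive representation this is so, by the theorems of Goldman--Millson \cite{GM88} and Simpson \cite{Sim92}: the germ is \emph{quadratic}, i.e.\ formally isomorphic to a cone defined by homogeneous quadrics. For hyperbolic $3$-manifolds, Kapovich and Millson \cite{KM96} found non-quadratic singularities at the trivial representation and at a representation into $\SO(3)$, and Cooper, Long and Thistlethwaite \cite{CLT06} found by computer infinitesimal projective deformations that do not integrate.

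In dimension $n\geq4$ the best understood manifolds are the congruence manifolds of simple type, which come from quadratic forms over totally real fields. Bergeron, Millson and Moeglin proved that for these, $H^1(\Gamma,\g)$ is spanned by totally geodesic hypersurfaces with coefficients, and also by restrictions of holomorphic forms on a complex ball quotient containing $M$. This led them to predict that the higher obstructions vanish and that the conformal and projective deformation spaces are cut out by
\begin{equation}\label{BMM}
[u,u]=0
\end{equation}
\cite[Remark after Theorem 1.7]{BMM17}. We know of no result on the terms $\kappa_j$, $j\geq3$, for these manifolds. The purpose of this paper is to show that the prediction is false, and to explain how the cubic term depends on the dimension and on the congruence hypothesis (see Theorems \ref{main1}, \ref{main2} and \ref{main3}). Call a class $u$ \emph{cubically obstructed} if it satisfies (\ref{BMM}) but is not tangent to any deformation modulo $t^4$.

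\begin{Thm*}
$(i)$ Let $\Gamma$ be a sufficiently small congruence lattice attached to the form
\[(2+\sqrt2)(v_1^2+v_2^2+v_3^2+v_4^2)-(1+\sqrt2)v_5^2\]
over $\Q(\sqrt2)$. Then $\Hom(\Gamma,\SL_5(\R))$ is not quadratic at the inclusion, and $H^1(\Gamma,\mathfrak{sl}_5(\C))$ contains a cubically obstructed class.

Now let $\Gamma\subseteq\SO(n,1)$ be any torsion-free cocompact arithmetic lattice of simple type with $n\geq4$, and let $G$ be $\SO(n+1,1)$, $\SO(n,2)$ or $\SL_{n+1}(\R)$.\\
$(ii)$ For some subgroup $\Gamma'\subseteq\Gamma$ of finite index, $H^1(\Gamma',\g)$ contains a real cubically obstructed class. In particular $\Hom(\Gamma',G)$ is not quadratic at the inclusion.\\
$(iii)$ If $\Gamma$ is a congruence lattice, then $\kappa_j=0$ for every odd $j$ with $2j+4\leq n$. In particular there is no cubically obstructed class when $n\geq10$.
\end{Thm*}

Parts (i) and (ii) are unconditional. Part (iii) uses the main theorem of \cite{BMM17}, and so shares its dependence on Arthur's endoscopic classification. Some weaker forms of the prediction are not decided here. We have no congruence counterexample for conformal deformations, the obstructed class in (i) is not claimed to be real, and for congruence lattices of large dimension we say nothing about the even terms $\kappa_4,\kappa_6,\dots$.

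The classes in (i) and (ii) come from bending along hypersurfaces which branch along totally geodesic submanifolds $Z$ of codimension $2$. Such bendings have been studied by several authors; see \cite{BS06}, \cite{Mon26} and the references there. We choose the bending weights so that the holonomy around each $Z$ is trivial to second order. Its cubic term then defines a cycle with coefficients. Weil rigidity shows that this cycle is an obstruction without indeterminacy, and the method of Millson and Raghunathan \cite{MR81} shows that it is not a boundary.

To obtain a cubic term one needs weights that jump across $Z$ inside a hypersurface, so the submanifolds $Z$ have to separate the hypersurfaces. In (i) we achieve this with the checkerboard coloring of a system of mirrors of one of Esselmann's reflection groups \cite{Ess96}. The main point is that the coloring is invariant under a congruence subgroup. In (ii) we use instead the virtual retractions of Bergeron, Haglund and Wise \cite{BHW11}. Part (iii) is proved by a different method. Evaluated on special cycles, $\kappa_j$ becomes a Hecke-invariant distribution on $(j+2)$-tuples of finite adelic vectors. This distribution has parity $(-1)^j$, whereas in large dimension every invariant distribution is even.

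The paper is organized as follows. In Section \ref{section1} we set up the obstruction calculus and prove the non-vanishing criterion. In Section \ref{section2} we prove (i): the mirrors are described in \ref{lattice}, the obstruction is computed in \ref{cubic}, and the obstructed class is found in \ref{class}. Sections \ref{section3} and \ref{section4} contain the proofs of (ii) and (iii). The last three sections are independent of each other.

\section*{Notations and conventions}

$F\subseteq\R$ is a totally real number field other than $\Q$, with ring of integers $\mathcal{O}$ and finite ad\`{e}les $\mathbb{A}_f$. $V$ is an $F$-vector space of dimension $n+1\geq5$ with a symmetric bilinear form $(\cdot,\cdot)$, of signature $(n,1)$ on $V_\R:=V\otimes_F\R$ and positive definite at the other real places. In particular $V$ is anisotropic. The words \emph{positive} and \emph{negative} refer to $V_\R$. We write $\HH$ for one sheet of the hyperboloid $(z,z)=-1$. If $\bx=(x_1,\dots,x_k)$ spans a positive definite $k$-dimensional subspace, then $\HH_\bx:=\HH\cap\bx^\perp$, co-oriented by $\bx$.

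For an $\mathcal{O}$-lattice $L\subseteq V$ and an integer $N\geq1$, let $\Gamma(N)$ be the group of $g\in\SO(V)$ with $(g-1)L\subseteq NL$. A \emph{lattice of simple type} is a torsion-free subgroup $\Gamma\subseteq\SO(V)$ that preserves $\HH$ and is commensurable with $\Gamma(1)$. It is a \emph{congruence lattice} if it contains some $\Gamma(N)$. The quotient $\Gamma\backslash\HH$ is compact, and so is the quotient of $\HH_\bx$ by the stabilizer of $\bx$ for $\bx\in V^k$.

$G$ is $\SO(n+1,1)$ or $\SO(n,2)$ (the \emph{orthogonal case}), or $\SL_{n+1}(\R)$ (the \emph{projective case}). We have $\g=\h\oplus\m$ with $\h=\mathfrak{so}(V_\R)$ and $[\m,\m]\subseteq\h$. Here $\m$ is $V_\R$, respectively the space of traceless self-adjoint endomorphisms of $V_\R$. The group $\OO(V_\R)$ acts on $\g$ by automorphisms. For $x\in V_\R$ define $\xi(x)\in\m$ by
\[\xi(x):=x,\qquad\text{respectively}\qquad\xi(x):=(\cdot,x)x-\tfrac{(x,x)}{n+1}\,\mathrm{Id}.\]
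With $x\wedge y:=(\cdot,y)x-(\cdot,x)y\in\h$ we have
\begin{equation}\label{bracket}
[\xi(x),\xi(y)]=\pm\,x\wedge y,\qquad\text{respectively}\qquad[\xi(x),\xi(y)]=(x,y)\,x\wedge y,
\end{equation}
where the sign depends only on $G$. A locally finite $\Gamma$-invariant sum $\sum Z\otimes v_Z$ of co-oriented totally geodesic subspaces of codimension $k$ with coefficients $v_Z\in\m$ is identified with its Poincar\'{e} dual class in $H^k(\Gamma,\m)$.

\section{Deformations of hyperbolic lattices}\label{section1}

In this section we recall the Kuranishi equations and describe a way to compute the cubic term geometrically. Throughout, $\Gamma$ is a lattice of simple type and $M=\Gamma\backslash\HH$. By Weil's rigidity theorem \cite{Wei62},
\begin{equation}\label{Weil}
H^1(\Gamma,\h)=0.
\end{equation}

\subsection{The Kuranishi equations}

Each point of $\HH$ determines a positive definite majorant of $(\cdot,\cdot)$, and hence a metric on the flat bundle over $M$ with fiber $\h\oplus\m$. Let $\Pi$ be the harmonic projection and $\mathcal{G}$ the Green operator, and identify cohomology with harmonic forms. For $u\in H^1(\Gamma,\g)$ put $\alpha_1:=u$ and, for $j\geq2$,
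\begin{equation}\label{kappa}
\alpha_j:=-\frac12d^*\mathcal{G}\sum_{a+b=j}[\alpha_a,\alpha_b],\qquad\kappa_j(u):=\frac12\Pi\sum_{a+b=j}[\alpha_a,\alpha_b].
\end{equation}
The formal germ (\ref{Kur}) is a miniversal deformation of the inclusion $\Gamma\subseteq G$ up to conjugation \cite{GM88}, \cite{GM90}. We use the same symbol $\kappa_j$ for the associated symmetric multilinear map. These maps commute with pullback to finite covers. By (\ref{Weil}), $\kappa_j$ takes values in $H^2(\Gamma,\h)$ for even $j$ and in $H^2(\Gamma,\m)$ for odd $j$.

Let $A=\R\oplus A_1\oplus A_2\oplus A_3$ be a finite-dimensional commutative algebra, graded as indicated, with maximal ideal $A_+$. A \emph{deformation over $A$} is a homomorphism $\Gamma\rightarrow\exp(\g\otimes A_+)\rtimes G$ lifting the inclusion. It has a first-order class $u\in H^1(\Gamma,\g)\otimes A_1$, and we then say that $u$ \emph{integrates over $A$}.

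\begin{Lem}\label{obstr}
Let $u\in H^1(\Gamma,\g)\otimes A_1$.\\
$(i)$ $u$ integrates over $A/A_3$ if and only if $[u,u]=0$ in $H^2(\Gamma,\g)\otimes A_2$.\\
$(ii)$ If $[u,u]=0$, then $u$ integrates over $A$ if and only if $\kappa_3(u)=0$.\\
$(iii)$ If $[u,u]=0$ and $\kappa_3(u)\neq0$, then $\Hom(\Gamma,G)$ is not quadratic at the inclusion.
\end{Lem}

\begin{proof}
For $u_i\in H^1(\Gamma,\g)\otimes A_i$, the element $u+u_2+u_3$ satisfies (\ref{Kur}) if and only if $[u,u]=0$ and $[u,u_2]+\kappa_3(u)=0$. The last two terms have coefficients in $\h$ and $\m$ respectively, which gives (i) and (ii). If $p_1+p_2$ is an $A/A_3$-point of a quadratic cone, with $p_i$ of degree $i$, then $p_1$ is an $A$-point with the same first-order part. This gives (iii).
\end{proof}

The same holds over $\C$. Taking $A$ to be polynomials in $t$ modulo $t^4$, we see that a real or complex class $u$ is cubically obstructed if and only if $[u,u]=0$ and $\kappa_3(u)\neq0$.

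\subsection{Bending along branched hypersurfaces}

Let $\mathcal{A}$ be a locally finite $\Gamma$-invariant set of hyperplanes of $\HH$. An \emph{axis} is a nonempty intersection of two distinct members of $\mathcal{A}$. We assume that distinct axes are disjoint. A \emph{face} is a component of the complement of the axes in a member of $\mathcal{A}$.

\begin{Def}
A \emph{bending datum} is a $\Gamma$-equivariant map $b$ from co-oriented faces to $\m\otimes A_1$ that changes sign with the co-orientation. If a path $c$ avoids the axes and crosses the faces $f_1,\dots,f_k$ transversely in this order, each co-oriented by $c$, put
\[T(c):=\exp b(f_1)\cdots\exp b(f_k).\]
We call $b$ \emph{closed} if for every co-oriented axis $Z$ there is a $v_Z\in\g\otimes A_3$ such that $T=\exp v_Z$ on a small positively oriented circle around $Z$.
\end{Def}

The element $\exp v_Z$ is central in $\exp(\g\otimes A_+)$, so the starting point on the circle does not matter. Being a combination of triple brackets of elements of $\m$, $v_Z$ lies in $\m\otimes A_3$. Fix a point $o\in\HH$ off the hyperplanes and paths $c_\gamma$ from $o$ to $\gamma o$. For closed $b$, the sum of the values of $b$ along $c_\gamma$ is a cocycle $u(\gamma)$. We also write $u$ for its class.

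\begin{Prop}\label{bend}
Let $b$ be a closed bending datum with class $u$. Then $[u,u]=0$. If $\sum Z\otimes v_Z\neq0$ in $H^2(\Gamma,\m)\otimes A_3$, then $\kappa_3(u)\neq0$.
\end{Prop}

\begin{proof}
$T(c)$ is invariant under homotopies in the complement of the axes, and the fundamental group of this complement is normally generated by the small circles. Hence for a loop $c$ we have $T(c)=\exp\sum_Z\mathrm{lk}(c,Z)v_Z$. Put $\rho(\gamma):=T(c_\gamma)\gamma$. Then
\[\rho(\gamma)\rho(\delta)\rho(\gamma\delta)^{-1}=\exp\beta(\gamma,\delta),\qquad\beta(\gamma,\delta):=\sum_Z\mathrm{lk}(c_\gamma\cdot\gamma c_\delta\cdot c_{\gamma\delta}^{-1},Z)\,v_Z,\]
and the cocycle $\beta$ represents $\sum Z\otimes v_Z$. In particular $\rho$ is a deformation over $A/A_3$, so $[u,u]=0$.

Suppose that $u$ is the class of a deformation $\rho'$ over $A$. After a conjugation, $\rho'=\exp(z_2+z_3)\rho$, where $z_i$ is a $1$-cochain with values in $\g\otimes A_i$ and $z_2$ is a cocycle. That $\rho'$ is a homomorphism means
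\[\beta(\gamma,\delta)+[u(\gamma),\gamma z_2(\delta)]+dz_3(\gamma,\delta)=0.\]
The $\m$-component of the middle term is the cup product of $u$ with the $\h$-component of $z_2$, so it is a coboundary by (\ref{Weil}). Thus $\beta$ is a coboundary. We conclude by Lemma \ref{obstr} (ii).
\end{proof}

\subsection{A non-vanishing criterion}

The arguments of this subsection are in the style of \cite{MR81} and \cite{JM87}.

\begin{Lem}\label{cong}
Each of the following holds for all sufficiently divisible $N$.\\
$(i)$ $\Gamma(N)$ is torsion-free and preserves $\HH$.\\
$(ii)$ Fix positive $x,y\in V$ and $R>0$. If $\tilde x\in x+NL$ and $\tilde y\in y+NL$ have the same norms as $x$ and $y$, then either $(\tilde x,\tilde y)=(x,y)$, or $\HH_{\tilde x}$ and $\HH_{\tilde y}$ are at distance greater than $R$. When $x=y$, the first alternative means $\tilde x=\tilde y$.\\
$(iii)$ Fix $N_0$ and a basis $x_1,\dots,x_n$ of a positive definite hyperplane of $V$. If $g\in\SO(V)$ and $gx_i\in x_i+NL$ for all $i$, then $g\in\Gamma(N_0)$.
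\end{Lem}

\begin{proof}
(i) Torsion-freeness is standard. Since $\Gamma(1)$ is finitely generated, its spinor norms form a finite subgroup of $F^\times/F^{\times2}$. Each nontrivial element of this subgroup is a non-square at some finite place, and the local spinor norm is locally constant. So for sufficiently divisible $N$ the spinor norm is trivial on $\Gamma(N)$, which therefore lies in the identity component of $\SO(V_\R)$.

(ii) The difference $(\tilde x,\tilde y)-(x,y)$ lies in $N\mathfrak{d}$ for a fixed fractional ideal $\mathfrak{d}$, and it is bounded at the definite places by the Cauchy--Schwarz inequality. If it is nonzero, the product formula makes it large at the remaining place, and then the hyperplanes are far apart. If $x=y$ and the difference is zero, then $\tilde x-\tilde y$ is isotropic and hence zero.

(iii) Let $x_{n+1}$ be the cross product of $x_1,\dots,x_n$. It is multilinear in them and compatible with $g$. Hence $g-1$ maps the basis $x_1,\dots,x_{n+1}$ of $V$ into $ND^{-1}L$, for an integer $D$ independent of $N$.
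\end{proof}

\begin{Prop}\label{nonzero}
Let $\bx\in V^2$ span a positive definite plane $U\subseteq V_\R$. Let $v\in\m$ be a nonzero vector of $U$ in the orthogonal case, and a nonzero traceless self-adjoint endomorphism of $U$, extended by zero, in the projective case. Fix $N_0$, let $N$ be sufficiently divisible, and let $\Gamma\subseteq\Gamma(N)$ have finite index. Suppose that $\phi:\OO(V)\bx\rightarrow\R$ is $\Gamma$-invariant, is supported in $\bx+NL^2$, is non-negative on $\Gamma(N_0)\bx$, and satisfies $\phi(\bx)>0$. Then
\[\sum_{g\bx\in\OO(V)\bx}\phi(g\bx)\,\HH_{g\bx}\otimes gv\neq0\quad\text{in }H^2(\Gamma,\m).\]
\end{Prop}

\begin{proof}
Note that $gv$ depends only on $g\bx$. Replacing $N_0$ by a multiple, we may assume that $\Gamma(N_0)$ preserves $\HH$. Complete $\bx$ by $\by=(y_1,\dots,y_{n-2})$ to a basis of a positive definite hyperplane of $V$. Define a linear form on $\m$ by $\ell(v'):=(v',y_1)$, respectively $\ell(v'):=(v'y_1,y_1)$. For a generic choice of $y_1$ we have $\ell(v)\neq0$.

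The stabilizer $\Gamma_\by$ preserves $\ell$, and $\Sigma:=\Gamma_\by\backslash\HH_\by$ is a closed orientable surface. Restrict our class to $\Sigma$, apply $\ell$ and integrate. The result is
\begin{equation}\label{inter}
\sum\phi(g\bx)\,(\HH_\by\cdot\HH_{g\bx})\,\ell(gv),
\end{equation}
where the sum is over the $\Gamma_\by$-orbits of those $g\bx$ in the support of $\phi$ for which $\HH_{g\bx}$ meets $\HH_\by$. For such a pair, $(g\bx,\by)$ has the same Gram matrix as $(\bx,\by)$ by Lemma \ref{cong} (ii). By Witt's theorem we may choose $g$ in $\SO(V)$ and fixing $\by$, and then $g\in\Gamma(N_0)$ by Lemma \ref{cong} (iii). So $\phi(g\bx)\geq0$, and $g$ preserves $\ell$, the plane $\HH_\by$ and its orientation. Hence every term of (\ref{inter}) is a non-negative multiple of $(\HH_\by\cdot\HH_\bx)\ell(v)=\pm\ell(v)$, and the term of $\bx$ is nonzero.
\end{proof}

\section{A congruence counterexample in dimension four}\label{section2}

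The goal of this section is to prove part (i) of the theorem. We take $F=\Q(\sqrt2)$, $\mathcal{O}=\mathbb{Z}[\sqrt2]$ and $G=\SL_5(\R)$.

\subsection{A system of mirrors}\label{lattice}

Let $\mathbb{B}$ be the algebra of Hamilton quaternions over $F$. Put
\[Q_8:=\{\pm1,\pm\mathbf{i},\pm\mathbf{j},\pm\mathbf{k}\},\qquad\omega:=\frac{-1+\mathbf{i}+\mathbf{j}+\mathbf{k}}2,\qquad\tau:=\frac{\mathbf{i}-\mathbf{j}}{\sqrt2}.\]
The binary octahedral group is $\mathcal{T}\cup\mathcal{T}\tau$. Here $\mathcal{T}=Q_8\langle\omega\rangle$ consists of $Q_8$ and the elements $(\pm1\pm\mathbf{i}\pm\mathbf{j}\pm\mathbf{k})/2$, and $\mathcal{T}\tau$ consists of the $24$ quaternions with two coordinates $\pm1/\sqrt2$ and two coordinates $0$. Its $\mathcal{O}$-span is an order $\mathcal{R}$. Let
\[V:=\mathbb{B}\oplus F,\qquad L:=\mathcal{R}\oplus\mathcal{O},\]
\[((q,a),(q',a')):=(2+\sqrt2)\,\mathrm{Re}(q\bar q')-(1+\sqrt2)aa'.\]
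This is the form in the theorem. The bilinear form
\[B:=\sqrt2\,(\cdot,\cdot)=(1+\sqrt2)\big(\mathrm{Tr}(q\bar q')-\sqrt2aa'\big)\]
is integral on $L$, and its reduction $\overline{B}$ modulo $\sqrt2$ is the reduction of $\mathrm{Tr}(q\bar q')$.

The Gram matrix of $1,\omega,\tau,\omega\tau$ for the trace form consists of two blocks $\left(\begin{smallmatrix}2&-1\\-1&2\end{smallmatrix}\right)$. Its determinant is odd, so there is a $\overline{B}$-orthogonal decomposition
\[L/\sqrt2L=\mathbb{F}_4\oplus\mathbb{F}_4\tau\oplus\mathbb{F}_2,\qquad\mathbb{F}_4=\{0,1,\omega,\omega^2\}.\]
For $e,e'\in\mathbb{F}_4^\times$ we have $\overline{B}(e,e')=1$ if and only if $e\neq e'$. Observe that
\begin{equation}\label{Q8}
(p-1)/\sqrt2\in\{0,-\sqrt2\}\cup\mathcal{T}\tau\qquad\text{for }p\in Q_8.
\end{equation}
Thus reduction maps $\mathcal{T}$ onto $\mathbb{F}_4^\times$ and $\mathcal{T}\tau$ onto $\mathbb{F}_4^\times\tau$, and its fibers are the cosets of $Q_8$.

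A \emph{root} is a vector $x\in L$ with $(x,x)=1$, and $\HH_x$ is its \emph{mirror}. The reflection
\begin{equation}\label{refl}
r_x(y)=y-\sqrt2B(y,x)x
\end{equation}
belongs to the group $\Delta$ of all $\gamma\in\OO(V)$ that preserve $\HH$ and satisfy $(\gamma-1)L\subseteq\sqrt2L$. Let $W_0\subseteq\Delta$ be generated by these reflections. The $48$ vectors $x_q:=(q,1)$ with $q\in\mathcal{T}\cup\mathcal{T}\tau$ are roots. We choose $\HH$ to contain a positive multiple $o$ of $(0,1)$.

\begin{Lem}\label{chamber}
$P:=\{z\in\HH:(x_q,z)\leq0\text{ for all }q\}$ is a chamber of $W_0$, and the $48$ mirrors $\HH_{x_q}$ are its walls.
\end{Lem}

\begin{proof}
We run Vinberg's algorithm \cite{Vin85}. For a root $(q,a)$, the distance $d$ from $o$ to the mirror satisfies $\sinh^2d=(1+\sqrt2)a^2$. We have $a\neq0$ because $2+\sqrt2$ is not a unit. At the definite place the conjugate $a'$ of $a$ satisfies $a'^2\leq1+\sqrt2$. If $|a|<1$, then $|aa'|<2$, so $a$ is a unit and $|a'|\geq1+\sqrt2$, which is impossible. Thus no mirror is closer to $o$ than the $\HH_{x_q}$, and these are walls of the chamber containing $o$.

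The outward root $x$ of any other wall would satisfy $(x_q,x)\leq0$ for all $q$. So it suffices to show that these inequalities imply $(x,x)\leq0$ for $x=(v,a)\in V_\R$. They read $\mathrm{Re}(v\bar q)\leq a/\sqrt2$, so $a>0$ unless $x=0$. Rescale so that $a=\sqrt2$; then $(x,x)=(2+\sqrt2)(|v|^2-\sqrt2)$. Let $v_1\geq\dots\geq v_4$ be the absolute values of the coordinates of $v$. We have
\[v_1\leq1,\qquad v_1+v_2\leq\sqrt2,\qquad v_1+v_2+v_3+v_4\leq2,\]
and hence $|v|^2\leq v_1^2+v_2(2-v_1)$. If $v_1\leq1/\sqrt2$, this is at most $2v_1\leq\sqrt2$. Otherwise it is at most
\[v_1^2+(\sqrt2-v_1)(2-v_1)=\sqrt2+(2v_1-\sqrt2)(v_1-1)\leq\sqrt2.\qedhere\]
\end{proof}

By the lemma every root is $W_0$-conjugate, and hence congruent modulo $\sqrt2$, to some $x_q$. We say that it is of the \emph{first kind} if $q\in\mathcal{T}$ and of the \emph{second kind} if $q\in\mathcal{T}\tau$. The kind is determined by the reduction, so it is preserved by $\Delta$. Let $\mathcal{A}$ and $\mathcal{A}'$ be the sets of mirrors of the first and second kind.

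\begin{Lem}\label{axes}
$(i)$ A mirror in $\mathcal{A}$ and a mirror in $\mathcal{A}'$ are disjoint or orthogonal.\\
$(ii)$ The axes of $\mathcal{A}$ are pairwise disjoint. Each lies on exactly four mirrors of $\mathcal{A}$, and consecutive ones make an angle $\pi/4$.
\end{Lem}

\begin{proof}
(i) For roots $x,y$ of different kinds, $B(x,y)$ is divisible by $\sqrt2$, so $(x,y)\in\mathcal{O}$. If the mirrors meet, both conjugates of $(x,y)$ have absolute value less than $1$, and so $(x,y)=0$.

(ii) It suffices to look at a point of $P$. The mirrors through it are those of the group generated by the reflections in the walls of $P$ through it. By (i), the mirrors of the first kind come from the walls of the first kind alone. For distinct $q,q'\in\mathcal{T}$ we have $\mathrm{Re}(q\bar q')=\frac12$ or $\mathrm{Re}(q\bar q')\leq0$. In the first case $(x_q,x_{q'})=-1/\sqrt2$, and in the second $(x_q,x_{q'})<-1$. Three unit vectors with mutual products $-1/\sqrt2$ have a negative sum. So at most two walls of the first kind pass through a point, and if there are two, they make an angle $\pi/4$.
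\end{proof}

Color a component of the complement of the mirrors in $\mathcal{A}$ black or white, according as it is separated from $o$ by an even or an odd number of them.

\begin{Prop}\label{color}
If $\gamma\in\Delta$ and $(\gamma-1)L\subseteq2L$, then $\gamma$ preserves the coloring.
\end{Prop}

\begin{proof}
Each $\gamma\in\Delta$ preserves or exchanges the two colors, which defines a homomorphism $\chi:\Delta\rightarrow\mathbb{F}_2$. Let $\delta(\gamma)\in\mathrm{End}(L/\sqrt2L)$ be the reduction of $(\gamma-1)/\sqrt2$. It is additive in $\gamma$, so
\[\chi'(\gamma):=\sum_{e\in\mathbb{F}_4^\times}\overline{B}(\delta(\gamma)e,\omega e)\]
is also a homomorphism. It suffices to show that $\chi=\chi'$. By Lemma \ref{chamber}, $\Delta$ is generated by the $r_{x_q}$ and the stabilizer $\Delta_P$ of $P$.

By (\ref{refl}), $\chi'(r_{x_q})=\sum_e\overline{B}(e,q)\overline{B}(q,\omega e)$. If $q\in\mathcal{T}$, exactly one term is nonzero. If $q\in\mathcal{T}\tau$, all terms vanish. In both cases the sum equals $\chi(r_{x_q})$.

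An element $\gamma\in\Delta_P$ permutes the $x_q$, so it fixes their sum $(0,48)$, and $\chi(\gamma)=0$. It permutes $\mathcal{T}\cup\mathcal{T}\tau$ without changing reductions. So for $q\in\mathcal{T}$ we have $\gamma q=pq$ with some $p\in Q_8$. By (\ref{Q8}), $\delta(\gamma)$ maps $\mathbb{F}_4$ into $\mathbb{F}_4\tau$, and hence $\chi'(\gamma)=0$.
\end{proof}

\subsection{The cubic obstruction}\label{cubic}

Fix orthogonal roots $y_1,y_2$ of the first kind, which exist by Lemma \ref{axes} (ii). For orthogonal unit vectors $x,x'$ put
\[E(x,x'):=(\cdot,x')x+(\cdot,x)x'\in\m.\]
Let $N$ be even and so divisible that Lemma \ref{cong} (i) holds, Lemma \ref{cong} (ii) holds for all pairs $(y_i,y_j)$, and Proposition \ref{nonzero} holds for $\bx=(y_1,y_2)$, $v=E(y_1,y_2)$ and an even $N_0$ such that $\Gamma(N_0)$ preserves $\HH$. Let $\Gamma:=\Gamma(N)$. Distinct roots in $\Gamma y_i$ then have disjoint mirrors, and a mirror from $\Gamma y_1$ meets a mirror from $\Gamma y_2$ only orthogonally.

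We define three $\m$-valued functions on the co-oriented faces of $\mathcal{A}$, each odd under change of co-orientation. Let $f$ be a face in the mirror of a root $x$.
\begin{itemize}
\item $w(f):=\xi(x)$ if $f$ is co-oriented from black to white. Note that $\xi(-x)=\xi(x)$.
\item For $i=1,2$, $s_i(f):=\xi(x)$ if $x\in\Gamma y_i$ and $f$ is co-oriented by $x$. If neither $x$ nor $-x$ lies in $\Gamma y_i$, then $s_i(f):=0$.
\end{itemize}
All three are $\Gamma$-equivariant; for $w$ this is Proposition \ref{color}. Put
\[A:=\R[\epsilon,\epsilon_1,\epsilon_2]/(\epsilon^2,\epsilon_1^2,\epsilon_2^2),\qquad b:=\epsilon w+\eps_1s_1+\epsilon_2s_2.\]

\begin{Lem}\label{holonomy}
The bending datum $b$ is closed. If $Z=\HH_{(x,x')}$ with $x\in\Gamma y_1$ and $x'\in\Gamma y_2$, then
\[v_Z=\pm\tfrac12\epsilon\epsilon_1\epsilon_2E(x,x'),\]
where the sign is determined by the color of the sector at $Z$ between the directions $x-x'$ and $x$. For all other axes $v_Z=0$.
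\end{Lem}

\begin{proof}
Write $Z=\HH_{(x,x')}$ with orthogonal roots $x,x'$, where $x\in\Gamma y_1$ if $Z$ lies on a mirror from $\Gamma y_1$, and $x'\in\Gamma y_2$ if $Z$ lies on a mirror from $\Gamma y_2$. Let $t$ be $\epsilon_1$ if $x\in\Gamma y_1$ and $0$ otherwise. Define $t'\in\{\epsilon_2,0\}$ likewise. Put $X:=\xi(x)$, $X':=\xi(x')$ and $E:=E(x,x')$. Then $[X,X']=0$, $[X',[X,E]]=-E$ and
\[Y_\pm:=\xi\Big(\frac{x\pm x'}{\sqrt2}\Big)=\frac12(X+X'\pm E).\]
Follow the circle with direction $x\cos\theta+x'\sin\theta$, starting just before $\theta=0$. If the starting sector is black, then
\[T=e^{(t'+\epsilon)X'}\,e^{-\epsilon Y_-}\,e^{(-t+\epsilon)X}\,e^{-\epsilon Y_+}\,e^{(-t'+\epsilon)X'}\,e^{-\epsilon Y_-}\,e^{(t+\epsilon)X}\,e^{-\epsilon Y_+}.\]
If it is white, $\epsilon$ is replaced by $-\epsilon$. The product is $1$ for $\epsilon=0$. With $a:=\mathrm{Ad}(e^{-tX})$ and $a':=\mathrm{Ad}(e^{t'X'})$, the coefficient of $\epsilon$ is
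\[2(X+X')-(a'Y_-+a'aY_++aY_-+Y_+)=-\tfrac12(1-a')(1-a)E=-\tfrac12tt'E.\qedhere\]
\end{proof}

In particular $w,s_1,s_2$ define classes in $H^1(\Gamma,\m)$, which we denote by the same letters.

\begin{Prop}\label{triple}
The cup products $[w,s_1]$, $[w,s_2]$ and $[s_1,s_2]$ vanish, while $\kappa_3(w,s_1,s_2)\neq0$.
\end{Prop}

\begin{proof}
By Lemma \ref{holonomy}, the cycle $\sum Z\otimes v_Z$ is $\pm\frac12\epsilon\epsilon_1\epsilon_2$ times a cycle of the shape considered in Proposition \ref{nonzero}. The function $\phi$ equals $\pm1$ on the orthogonal pairs in $\Gamma y_1\times\Gamma y_2$, vanishes elsewhere, and is normalized by $\phi(y_1,y_2)=1$. By Proposition \ref{color} it is non-negative on the $\Gamma(N_0)$-orbit of $(y_1,y_2)$. So the cycle is nonzero in cohomology. Proposition \ref{bend} now shows that $u=\epsilon w+\epsilon_1s_1+\epsilon_2s_2$ satisfies $[u,u]=0$ and
\[\kappa_3(u)=6\epsilon\epsilon_1\epsilon_2\,\kappa_3(w,s_1,s_2)\neq0.\qedhere\]
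\end{proof}

\subsection{An obstructed class}\label{class}

Proposition \ref{triple} already shows that the deformation space is not quadratic. To see that this is not only a matter of nilpotents, we cancel $[w,w]$ using the mirrors of the second kind. The isometry $(q,a)\mapsto(q\tau,a)$ preserves $L$, normalizes $\Gamma$, and exchanges $\mathcal{A}$ and $\mathcal{A}'$. Let $w'$ be the image of $w$ under it.

\begin{Lem}\label{commute}
The cup products $[w',w]$, $[w',s_i]$ and $[s_i,s_i]$ vanish.
\end{Lem}

\begin{proof}
Each of $w,w',s_i$ is the system of jumps of an $\m$-valued function $\Psi$ on $\HH$ that is locally constant off the mirrors. Smooth $\Psi$ with a radial kernel of small radius $\varrho$. The differential of the smoothed function is a $\Gamma$-invariant closed form representing the class. At a point $z$ it takes values in the span of those $\xi(x)$ for which $\Psi$ jumps across $\HH_x$ within distance $\varrho$ of $z$. By cocompactness we can choose $\varrho$ so that any two mirrors within distance $\varrho$ of a common point meet. In each of the products considered, two such mirrors are equal or orthogonal, so the corresponding $\xi(x)$ commute by (\ref{bracket}). Thus the brackets of the forms vanish pointwise.
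\end{proof}

\begin{Lem}\label{cancel}
There is a $\lambda\in\C$ such that $[w,w]+\lambda^2[w',w']=0$.
\end{Lem}

\begin{proof}
The reflections in the vectors $(q,0)$, $q\in\mathcal{T}\cup\mathcal{T}\tau$, generate the symmetry group of the $24$-cell $\mathcal{T}$, a Weyl group of type $F_4$. It preserves $L$, $P$ and the two kinds of mirrors, and it contains $\Delta_P$. Let $W$ be the group it generates together with $W_0$. Then $\Gamma$ is normal in $W$, and $W$ multiplies $w$ and $w'$ by signs. Hence $[w,w]$ and $[w',w']$ lie in $H^2(\Gamma,\h)^{W/\Gamma}=H^2(W,\h)$. By symmetry they are both zero or both nonzero, so it suffices to show that this space is one-dimensional.

A chamber of $W$ is the intersection of $P$ with a Weyl chamber. It has the four walls of the latter and the two walls $\HH_{x_q}$ with $q$ dominant. The two dominant $q$ point along the fundamental weights at the ends of the $F_4$ diagram and make an angle $\pi/4$. So the two $x_q$ are orthogonal, and each is joined to one end of the diagram by an edge of weight $\frac12\sqrt{2+\sqrt2}=\cos\frac\pi8$. Thus $W$ has the linear diagram with labels $8,3,4,3,8$, and its chamber is one of Esselmann's polytopes \cite{Ess96}. It is combinatorially a product of two triangles, with $1,6,15,18,9$ faces of codimension $k=0,\dots,4$.

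The cohomology of $W$ is computed by the cochains on these faces with values in the invariants of their stabilizers. In codimension $k$ the invariants in $\h\cong\bigwedge^2V_\R$ have dimension $\binom{5-k}2$. So the Euler characteristic of $H^*(W,\h)$ is
\[10-6\cdot6+15\cdot3-18\cdot1=1.\]
The cohomology vanishes in degrees $0$ and $1$, and hence in degrees $3$ and $4$ by Poincar\'{e} duality for $\Gamma$. Therefore $\dim H^2(W,\h)=1$.
\end{proof}

\begin{Thm}\label{main1}
For every subgroup $\Gamma'$ of finite index in the congruence lattice $\Gamma(N)$, the scheme $\Hom(\Gamma',\SL_5(\R))$ is not quadratic at the inclusion, and $H^1(\Gamma',\mathfrak{sl}_5(\C))$ contains a cubically obstructed class.
\end{Thm}

\begin{proof}
Restriction to $\Gamma'$ is injective on cohomology and commutes with $\kappa_2$ and $\kappa_3$, so the three preceding results hold for $\Gamma'$. The first assertion follows from Proposition \ref{triple} and Lemma \ref{obstr} (iii).

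The cup product vanishes identically on each of the two complex subspaces $I_\pm$ spanned by $w\pm\lambda w'$, $s_1$ and $s_2$. Since
\[\kappa_3(w+\lambda w',s_1,s_2)+\kappa_3(w-\lambda w',s_1,s_2)=2\kappa_3(w,s_1,s_2)\neq0,\]
the cubic map $\kappa_3$ is nonzero at some point of $I_+$ or $I_-$. That point is cubically obstructed.
\end{proof}

\section{Obstructed classes in every dimension}\label{section3}

We return to an arbitrary $V$ and to all three groups $G$, and prove part (ii) of the theorem. We first compute the holonomy around one axis, and then realize the resulting configuration in a finite cover.

\subsection{Six hyperplanes through an axis}

Fix orthogonal positive vectors $e,e'\in V$. Let $U$ be their real span, $Z:=\HH_{(e,e')}$, and $x_i:=e+ie'$ for $0\leq i\leq5$. A small positively oriented circle around $Z$, suitably started, crosses $\HH_{x_0},\dots,\HH_{x_5}$ in the directions $x_0,\dots,x_5$. It then crosses them again in the same order and in the opposite directions.

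Let $(a_0,a_1,a_2,a_3):=(1,-3,3,-1)$. As $\xi(x_i)$ is a polynomial of degree at most $2$ in $i$, we have $\sum_{i\leq3}a_i\xi(x_i)=0$. Hence, over $A=\R[t]/(t^4)$,
\[g(t):=e^{ta_0\xi(x_0)}\cdots e^{ta_3\xi(x_3)}=\exp(t^2J+t^3D),\qquad J=\frac12\sum_{i<j\leq3}a_ia_j[\xi(x_i),\xi(x_j)],\]
for some $D\in\m$. We have $x_i\wedge x_j=(j-i)\,e\wedge e'$ and
\[\sum_{i<j\leq3}a_ia_j(j-i)=-6,\qquad\sum_{i<j\leq3}a_ia_j(j-i)(x_i,x_j)=-6(e,e)-18(e',e').\]
So by (\ref{bracket}), $J$ is a nonzero multiple of $e\wedge e'$ in all cases. The same is true of $[\xi(x_4),\xi(x_5)]$. Choose $a_4,a_5\in\R$ such that $X:=a_4\xi(x_4)$ and $Y:=a_5\xi(x_5)$ satisfy $[X,Y]=-J$. The Campbell--Hausdorff formula gives
\begin{equation}\label{CH}
g(\pm t)\,e^{tX}e^{tY}e^{-tX}e^{-tY}=\exp\big(t^3(\tfrac12C\pm D)\big),\qquad C:=[X+Y,[X,Y]].
\end{equation}

\begin{Lem}\label{Cnonzero}
The element $v=C$ satisfies the hypothesis of Proposition \ref{nonzero}.
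\end{Lem}

\begin{proof}
$[X,Y]$ is a nonzero infinitesimal rotation of $U$. In the orthogonal case $X+Y$ is a nonzero vector of $U$, and hence so is $C$. In the projective case $X+Y$ is self-adjoint and preserves $U$. It is not scalar on $U$, because $X$ and $Y$ do not commute there. So its commutator with the rotation is a nonzero traceless self-adjoint endomorphism of $U$.
\end{proof}

\subsection{A finite cover}

For a given $N$, let $\Lambda_i\subseteq\Gamma(N)$ be the stabilizer of $x_i$, and $\Lambda_Z$ the stabilizer of $(e,e')$. Let $\Lambda$ be the abstract amalgam of $\Lambda_0,\dots,\Lambda_5$ over $\Lambda_Z$.

\begin{Prop}\label{cover}
For sufficiently divisible $N$ the natural map $\Lambda\rightarrow\Gamma(N)$ is injective, and $\Lambda$ is a retract of a subgroup $\Gamma_1\subseteq\Gamma(N)$ of finite index with the following properties. The hyperplanes $\gamma\HH_{x_i}$, with $0\leq i\leq5$ and $\gamma\in\Gamma_1/\Lambda_i$, are distinct. Their axes are the $\gamma Z$ with $\gamma\in\Gamma_1/\Lambda_Z$. These are pairwise disjoint, and $\gamma Z$ lies on exactly the six hyperplanes $\gamma\HH_{x_i}$.
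\end{Prop}

\begin{proof}
We begin with a standard combination argument, cf.\ \cite{BC08}. Fix a large $R$. If $\gamma\in\Lambda_i\smallsetminus\Lambda_Z$ and $j\neq i$, then $\gamma x_j\neq x_j$. So by Lemma \ref{cong} (ii) we may assume that $Z$ and $\gamma Z$ are at distance greater than $R$.

Glue the six closed manifolds $\Lambda_i\backslash\HH_{x_i}$ along their common hypersurface $\Lambda_Z\backslash Z$. The result has fundamental group $\Lambda$. Its universal cover $\mathcal{X}$ is a tree of hyperplanes, with a $\Lambda$-equivariant map to $\HH$. A geodesic of $\mathcal{X}$ maps to a broken geodesic whose inner segments are longer than $R$. At a break, the components of the velocity along the axis agree. So the angle there is at least the smaller of $\pi/2$ and the least dihedral angle between the $\HH_{x_i}$. For $R$ large in terms of this angle, such broken geodesics are uniform quasi-geodesics with distinct endpoints. Hence $\mathcal{X}\rightarrow\HH$ is an injective quasi-isometric embedding. It follows that $\Lambda$ embeds in $\Gamma(N)$ as a convex cocompact subgroup.

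By \cite[Theorem 1.4]{BHW11}, every geometrically finite subgroup of an arithmetic lattice of simple type is a retract of a subgroup of finite index. In particular it is separable. The compact set $\Lambda\backslash\mathcal{X}$ embeds in $\Lambda\backslash\HH$, so by Scott's criterion \cite{Sco78} it embeds in an intermediate finite cover of $\Gamma(N)\backslash\HH$. Intersecting the two subgroups of finite index, we get a group $\Gamma_1$ that retracts onto $\Lambda$ and satisfies $\gamma\mathcal{X}\cap\mathcal{X}=\emptyset$ for $\gamma\in\Gamma_1\smallsetminus\Lambda$. The remaining assertions hold because they hold in $\mathcal{X}$.
\end{proof}

\begin{Thm}\label{main2}
Every lattice of simple type has a subgroup $\Gamma'$ of finite index such that $H^1(\Gamma',\g)$ contains a real cubically obstructed class.
\end{Thm}

\begin{proof}
Take $N$ as in Proposition \ref{cover}, and so that Proposition \ref{nonzero} applies to $(e,e')$ and $C$. For $i\leq3$, let $\sigma_i$ be the function with values $\pm1$ on the faces in $\HH_{x_i}$ that changes sign across every axis and equals $1$ on the face crossed first by our circle around $Z$. For $i=4,5$ let $\sigma_i:=1$. The group $\Lambda_i$ multiplies $\sigma_i$ by a character which is trivial on $\Lambda_Z$. These characters define a character of $\Lambda$, and by the retraction a character $\chi:\Gamma_1\rightarrow\{\pm1\}$. Thus
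\[\sigma(\gamma f):=\chi(\gamma)\sigma_i(f),\qquad\gamma\in\Gamma_1,\quad f\subseteq\HH_{x_i},\]
is a well-defined function on all faces. It is invariant under $\Gamma_2:=\ker\chi$.

Define two bending data $b^\pm$ for $\Gamma_2$. On a face $f\subseteq\gamma\HH_{x_i}$ co-oriented by $\gamma x_i$, put
\[b^\pm(f):=\begin{cases}\frac12(1\pm\sigma(f))\,ta_i\xi(\gamma x_i)&(i\leq3),\\
\pm\sigma(f)\,ta_i\xi(\gamma x_i)&(i=4,5).\end{cases}\]
If $\pm\chi(\gamma)=1$, the holonomy of $b^\pm$ around $\gamma Z$ is the conjugate by $\gamma$ of
\[g(t)\,e^{tX}e^{tY}e^{-tX}e^{-tY}.\]
If $\pm\chi(\gamma)=-1$, it is the conjugate by $\gamma$ of
\[e^{-tX}e^{-tY}g(-t)\,e^{tX}e^{tY}.\]
Up to a cyclic permutation these are the two words in (\ref{CH}). So both data are closed, with
\[v^\pm_{\gamma Z}=t^3\,\gamma\big(\tfrac12C\pm\chi(\gamma)D\big).\]
The sum of their two cycles is $t^3\sum_{\gamma\in\Gamma_1/\Lambda_Z}\gamma Z\otimes\gamma C$. This is nonzero in cohomology by Lemma \ref{Cnonzero} and Proposition \ref{nonzero}, applied to the indicator function of $\Gamma_1(e,e')$. By Proposition \ref{bend}, the class of $b^+$ or of $b^-$ is cubically obstructed. It remains so on every subgroup of finite index in $\Gamma_2$, in particular on the intersection of $\Gamma_2$ with the given lattice.
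\end{proof}

\section{A parity theorem for congruence lattices}\label{section4}

In this section we prove part (iii) of the theorem. Let $\widetilde{G}:=\mathrm{Spin}(V)$. For a finite place $p$ of $F$, write $V_p:=V\otimes_FF_p$, and let $K_p\subseteq\widetilde{G}(F_p)$ be the stabilizer of the completion of $L$. We assume $n\geq7$.

\subsection{Special cycles}

Let $k\in\{1,2\}$. A \emph{datum of degree $k$} is a pair $(\bx,v)$, where $\bx\in V^k$ spans a positive definite $k$-dimensional subspace and $v\in\m$ is fixed by the stabilizer of $\bx$ in $\OO(V_\R)$. We use the following case of the theorem of Bergeron, Millson and Moeglin, in which the coefficients $v$ are the harmonic projections of tensors in the entries of $\bx$.

\begin{Prop}[{\cite[Theorem 1.14]{BMM17}}]\label{span}
Let $\Gamma$ be a congruence lattice and $n>3k$. Then $H^k(\Gamma,\m)$ is spanned by the classes $\sum_{\gamma\bx\in\Gamma\bx}\HH_{\gamma\bx}\otimes\gamma v$, where $(\bx,v)$ runs through the data of degree $k$.
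\end{Prop}

We rewrite these classes as weighted cycles, in the manner of Kudla \cite{Kud97}. Let $\mathcal{S}(\bx)$ be the restricted tensor product of the spaces $C^\infty_c(\widetilde{G}(F_p)\bx)$ with respect to the indicator functions of the sets $K_p\bx$. It is a smooth representation of $\widetilde{G}(\mathbb{A}_f)$. For $\phi\in\mathcal{S}(\bx)$ the cycle
\[\sum_{g\bx\in\widetilde{G}(F)\bx}\phi(g\bx)\,\HH_{g\bx}\otimes gv\]
is locally finite and invariant under some lattice of simple type. Let $\eta(\phi)=\eta_{\bx,v}(\phi)$ be its harmonic representative, viewed as an $\m$-valued $k$-form on $\HH$. It does not depend on the lattice, and the map $\phi\mapsto\eta(\phi)$ is $\widetilde{G}(F)$-equivariant. Let $\varepsilon$ be the automorphism of $\g$ induced by $-1\in\OO(V)$, and put $\phi^-(\by):=\phi(-\by)$.

\begin{Lem}\label{weighted}
$(i)$ Each class in Proposition \ref{span} is represented by a finite sum of forms $\eta_{\bx',v'}(\phi)$.\\
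$(ii)$ We have $-\bx\in\widetilde{G}(F)\bx$. Hence $\phi\mapsto\phi^-$ preserves $\mathcal{S}(\bx)$, and $-K_p\bx=K_p\bx$ for almost all $p$.\\
$(iii)$ $\eta(\phi^-)=(-1)^k\varepsilon\,\eta(\phi)$.
\end{Lem}

\begin{proof}
(i) Choose a compact open subgroup $K\subseteq\widetilde{G}(\mathbb{A}_f)$ such that $\widetilde{\Gamma}:=\widetilde{G}(F)\cap K$ maps into $\Gamma$. Then $\Gamma\bx$ is a finite union of $\widetilde{\Gamma}$-orbits. Applying what follows to a representative of each, it suffices to show that $\widetilde{G}(F)\bx\cap K\bx=\widetilde{\Gamma}\bx$. If $g\in\widetilde{G}(F)$ and $g\bx\in K\bx$, then $g^{-1}K$ meets $\mathrm{Spin}(\bx^\perp)(\mathbb{A}_f)$ in a nonempty open set. By strong approximation this set contains a rational point $h$. Then $gh\in\widetilde{\Gamma}$ and $gh\bx=g\bx$.

(ii) Let $(e_i)$ be an orthogonal basis of the span of $\bx$. The numbers $(e_i,e_i)$ are totally positive, so by the Hasse--Minkowski theorem they are the norms of vectors $e_i'\in\bx^\perp$. The product of the reflections in all the $e_i$ and $e_i'$ sends $\bx$ to $-\bx$, and it has determinant $1$ and trivial spinor norm. So it lifts to $\widetilde{G}(F)$, and a lift lies in $K_p$ for almost all $p$.

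(iii) Replacing $g\bx$ by $-g\bx$ does not change the subspace $\HH_{g\bx}$. It multiplies the co-orientation by $(-1)^k$ and replaces $gv$ by $\varepsilon gv$.
\end{proof}

\subsection{Invariant distributions}

Let $(\bx_1,v_1),\dots,(\bx_j,v_j)$ be data of degree $1$, and let $(\bx_0,v_0)$ be a datum of degree $2$. Put
\[\mathcal{S}:=\bigotimes_{i=0}^j\mathcal{S}(\bx_i),\qquad\mathcal{Y}_p:=\prod_{i=0}^j\widetilde{G}(F_p)\bx_i\subseteq V_p^{j+2}.\]

\begin{Prop}\label{even}
If $n\geq2j+4$, then every $\widetilde{G}(F)$-invariant linear form $\mu$ on $\mathcal{S}$ satisfies $\mu(\phi^-)=\mu(\phi)$.
\end{Prop}

\begin{proof}
We first show that $-1$ preserves every $\widetilde{G}(F_p)$-orbit in $\mathcal{Y}_p$. The span of the entries of $\by\in\mathcal{Y}_p$ is the orthogonal sum of a nondegenerate plane and a subspace of dimension at most $j$. So it lies in a nondegenerate subspace $V'\subseteq V_p$ of dimension at most $2j+2$, and $\dim V'^\perp\geq3$. The spinor norm on $\SO(V'^\perp)$ is therefore surjective \cite[91:6]{OMe63}. Hence some $h\in\OO(V'^\perp)$ has the same determinant and spinor norm as $-1_{V'}$. The element $-1_{V'}\oplus h$ lifts to $\widetilde{G}(F_p)$ and sends $\by$ to $-\by$.

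An invariant distribution on a single orbit, if nonzero, is unique up to a scalar and is a multiple of a positive measure. So it is fixed by the involution $-1$. Thus no orbit carries a nonzero distribution that is invariant under $\widetilde{G}(F_p)$ and odd. Since the action is algebraic, the localization principle of Gelfand--Kazhdan and Bernstein--Zelevinsky \cite[\S6]{BZ76} implies that every $\widetilde{G}(F_p)$-invariant distribution on $\mathcal{Y}_p$ is even.

By strong approximation and the smoothness of $\mathcal{S}$, the form $\mu$ is invariant under $\widetilde{G}(\mathbb{A}_f)$. We may assume that $\phi=\bigotimes_p\phi_p$. By Lemma \ref{weighted} (ii), $\phi_p^-=\phi_p$ for almost all $p$. At each of the remaining places, $\mu$ is an invariant distribution on $\mathcal{Y}_p$ when the other factors are fixed. So replacing $\phi_p$ by $\phi_p^-$, one place at a time, does not change its value.
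\end{proof}

\subsection{Vanishing of the odd terms}

We now complete the proof of the theorem.

\begin{Thm}\label{main3}
Let $\Gamma$ be a congruence lattice of simple type, and let $j\geq3$ be odd with $2j+4\leq n$. Then $\kappa_j$ vanishes identically on $H^1(\Gamma,\g)$.
\end{Thm}

\begin{proof}
Let $\langle\cdot,\cdot\rangle$ be the $L^2$-product of forms divided by the volume. With data as above, define
\[\mu(\phi_0\otimes\dots\otimes\phi_j):=\big\langle\kappa_j(\eta(\phi_1),\dots,\eta(\phi_j)),\eta(\phi_0)\big\rangle,\]
computed on any arithmetic quotient to which all the forms descend. The operators in (\ref{kappa}) commute with pullback to finite covers and with isometries. Hence $\mu$ is a well-defined $\widetilde{G}(F)$-invariant linear form on $\mathcal{S}$.

The automorphism $\varepsilon$ preserves the bracket, the flat connection and the metric, so it commutes with $\kappa_j$ and preserves $\langle\cdot,\cdot\rangle$. By Lemma \ref{weighted} (iii),
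\[\mu(\phi^-)=(-1)^{j+2}\mu(\phi)=-\mu(\phi).\]
Proposition \ref{even} now gives $\mu=0$ for every choice of data. Let $u\in H^1(\Gamma,\g)=H^1(\Gamma,\m)$. By Proposition \ref{span} and Lemma \ref{weighted} (i), both $u$ and $\kappa_j(u)\in H^2(\Gamma,\m)$ are finite sums of forms $\eta(\phi)$. Therefore $\langle\kappa_j(u),\kappa_j(u)\rangle=0$.
\end{proof}

\begin{Rmk}
For $n\geq10$, Theorems \ref{main2} and \ref{main3} show that the cubic term vanishes on every congruence lattice in a commensurability class of simple type, but not on every lattice in the class. In particular the groups $\Gamma_2$ of Section \ref{section3} are then not congruence lattices, and this is visible in the singularity of their deformation spaces.
\end{Rmk}

\end{document}
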